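\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{known}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\title{\Large\bf Counting multiplicative Diophantine approximations\\ on every fibre}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $\alpha,\gamma\in\R^d$, $\delta\in\R$ and a positive non-increasing function $\psi$. We prove that
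\[
\|n\alpha_1-\gamma_1\|\cdots\|n\alpha_d-\gamma_d\|\,\|n\beta-\delta\|<\psi(n)
\]
has infinitely many solutions for almost every $\beta$ if and only if the expected number of solutions is infinite. No Diophantine condition is imposed on $\alpha$, $\gamma$ or $\delta$. We also obtain an almost sure asymptotic formula for the number of solutions, with an essentially optimal error term, on fibres of every dimension. This completes the fibre theorems of Beresnevich, Haynes and Velani and of Chow and Technau. The proof rests on a bound for the number of greatest common divisors that occur within and between Bohr sets.
\end{abstract}

\tableofcontents

\part{\Large The problem and the main results}

\section*{Notation}

We write $\|x\|$ for the distance from $x$ to $\Z$, $|E|$ for Lebesgue measure and $\#S$ for cardinality. The symbols $\ll$, $\gg$ and $\asymp$ have their usual meaning. We put $x/0=\infty$ for $x>0$. The \emph{divisor bound} is the fact that $q\in\N$ has $O_\ve(q^\ve)$ divisors. Throughout, $\psi:\N\to(0,\infty)$ is non-increasing.

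\section{Multiplicative approximation on fibres}

\subsection{Background}

Given $d\ge0$ and $\alpha,\gamma\in\R^d$, let
\[
\rho_i(n):=\|n\alpha_i-\gamma_i\|,\qquad \Pi(n):=\rho_1(n)\cdots\rho_d(n).
\]
For $\delta\in\R$, let $W(\psi)$ be the set of $\beta\in[0,1]$ for which
\begin{equation}\label{ineq}
\Pi(n)\,\|n\beta-\delta\|<\psi(n)
\end{equation}
has infinitely many solutions $n\in\N$. When the shifts $\gamma,\delta$ vanish, Gallagher \cite{Gal} showed that for almost every $\alpha$ the measure of $W(\psi)$ is $0$ or $1$ according as
\begin{equation}\label{series}
\sum_{n\ge2}\psi(n)(\log n)^d
\end{equation}
converges or diverges. This says nothing about any particular fibre $\{\alpha\}\times\R$. Beresnevich, Haynes and Velani obtained the first divergence theorem on a prescribed fibre \cite[Theorem 2.1]{BHV}.

\begin{known}[Beresnevich, Haynes \& Velani]
Let $d=1$ and $\gamma=\delta=0$. Suppose that \eqref{series} diverges and that the continued fraction denominators $q_j$ of $\alpha$ satisfy $\liminf q_j^{3-\ve}\psi(q_j)\ge1$ for some $\ve>0$. Then $|W(\psi)|=1$.
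\end{known}

They also proved a convergence theorem, assuming upper bounds for sums of reciprocals. Chow \cite{Chow} used the structure of Bohr sets to allow any $\gamma$ when $\alpha$ is irrational and not Liouville. Chow and Technau then treated higher dimensions \cite{CT1} and arbitrary $\delta$ \cite{CT2}. Let $\omega^\times(\alpha)$ be the supremum of the $w$ for which $\prod_i\|n\alpha_i\|<n^{-w}$ infinitely often.

\begin{known}[Chow \& Technau]
Let $d\ge1$ and $\omega^\times(\alpha)<d/(d-1)$. If \eqref{series} diverges, then $|W(\psi)|=1$ for all $\gamma$ and $\delta$.
\end{known}

For $d=1$ and Liouville $\alpha$ they obtained full measure when $\psi(n)\asymp 1/(n\log^2n)$. They also showed that this fails for suitable $\alpha,\gamma$ once $\psi$ is divided by any function increasing to infinity. So \eqref{series} is not the right series on a general fibre. More recently, Li, Tan and Zhou \cite{LTZ} studied the variant with $\|n\alpha\|^s$ in place of $\Pi(n)$. For $s>1$ their conditions for zero and full measure leave a gap.

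Less is known about the number of solutions. Asymptotic formulae were given by Schmidt \cite{Sch} for $d=0$, and by Wang and Yu \cite{WY} for zero shifts and almost every $(\alpha,\beta)$. On a fibre, Chow and Technau \cite{CT3} proved a lower bound, assuming that $\omega^\times(\alpha)<d/(d-1)$, that $\delta=0$ and that $\psi$ decays polynomially.

The difficulty is that $\Psi=\psi/\Pi$ is not monotonic. With two or more free coordinates, the zero-one law holds without monotonicity, by work of Hauke-Treuer and Ram\'irez \cite{HR} and of Tan and Zhou \cite{TZ}. With one free coordinate it does not \cite{DS}. There the theorem of Koukoulopoulos and Maynard \cite{KM}, and the inhomogeneous version announced in \cite{OAI}, require $\sum\varphi(n)\Psi(n)/n=\infty$. Even for $\Psi=\psi/\Pi$ this is stronger than $\sum\Psi(n)=\infty$; see Example~\ref{ex}. None of these results is used below.

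\subsection{The main results}

The expected number of solutions $n\le N$ of \eqref{ineq} is
\[
\Phi(N):=\sum_{n\le N}\min\Big\{1,\frac{2\psi(n)}{\Pi(n)}\Big\}.
\]
This quantity governs the problem on every fibre.

\begin{theorem}\label{T1}
Let $\alpha,\gamma\in\R^d$ and $\delta\in\R$ be arbitrary. If $\Phi$ is bounded, then $|W(\psi)|=0$. Otherwise $|W(\psi)|=1$ and, for every $\ve>0$ and almost every $\beta$,
\[
\#\{n\le N:\eqref{ineq}\text{ holds}\}=\Phi(N)+O\big(\Phi(N)^{1/2+\ve}\big).
\]
\end{theorem}

Only one property of $\psi/\Pi$ enters the proof.

\begin{definition}
Let $C\ge1$. A function $\Psi:\N\to[0,\infty]$ is \emph{$C$-admissible} with respect to $\alpha,\gamma\in\R^d$ if
\[
\Psi(n)\le C\Psi(m)\quad\text{whenever}\quad n/2\le m\le n\ \text{ and }\ \rho_i(m)\le2\rho_i(n)\ \text{ for all } i.
\]
\end{definition}

The function $\psi/\Pi$ is $2^d$-admissible. So Theorem~\ref{T1} follows from the Borel--Cantelli Lemma and the case $\ell=1$ of the next result, which covers fibres of any dimension.

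\begin{theorem}\label{T2}
Let $\Psi$ be $C$-admissible with respect to $\alpha,\gamma\in\R^d$. Let $\ell\ge1$, $\delta\in\R^\ell$ and $0<\ve<1/2$. Put
\[
E_n:=\Big\{\beta\in[0,1]^\ell:\prod_{j=1}^\ell\|n\beta_j-\delta_j\|<\Psi(n)\Big\},
\]
and let $Q(\beta,N):=\#\{n\le N:\beta\in E_n\}$ and $\Phi(N):=\sum_{n\le N}|E_n|$. Then
\begin{equation}\label{max}
\int_{[0,1]^\ell}\max_{N'\le N}\big|Q(\beta,N')-\Phi(N')\big|\,d\beta\ \ll\ \Phi(N)^{1/2+\ve},
\end{equation}
with a constant depending only on $d,\ell,C,\ve$. If $\Phi$ is unbounded, then for almost every $\beta$
\begin{equation}\label{asym}
Q(\beta,N)=\Phi(N)+O\big(\Phi(N)^{1/2+\ve}\big).
\end{equation}
\end{theorem}

\begin{remark}
The function $\psi(n)\prod_i\rho_i(n)^{-s_i}$ is admissible for any $s_i>0$. Thus Theorem~\ref{T2} also gives the exact criterion in the setting of \cite{LTZ}.
\end{remark}

\begin{example}\label{ex}
Choose even $q_j\in\N$ with $q_j^4\mid q_{j+1}$ and $\varphi(q_j)/q_j\le j^{-2}$, and put $q_0=0$. Let $d=1$, $\alpha=\sum_{j\ge1}1/q_j$, $\gamma=0$, $\delta=1/4$, and $\psi(n)=\|q_j\alpha\|/4$ for $q_{j-1}<n\le q_j$. For $n<q_j$ we have $\|n\alpha\|\ge1/(2q_j)$, while $\|q_j\alpha\|\le2q_j^{-3}$. Hence $\Psi=\psi/\Pi$ is summable off the sequence $(q_j)$, and $\Psi(q_j)=1/4$. It follows that $\sum\varphi(n)\Psi(n)/n$ converges although $\Phi$ is unbounded.

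Moreover, the events $\|q_j\beta-1/4\|<1/4$ are independent and have probability $1/2$. By the law of the iterated logarithm, Theorem~\ref{T1} is false with $\ve=0$. We do not know whether $\Phi^\ve$ can always be replaced by a power of $\log\Phi$, as it can in \cite{Sch}.
\end{example}

\begin{remark}
Here is the plan of the proof. The correlation between $E_n$ and $E_m$ is governed by $\gcd(n,m)$. A Bohr set may consist entirely of highly composite numbers, so counting divisors of $n$ is too wasteful. We show instead that few divisors of a typical $n$ actually occur as $\gcd(n,m)$ for a strongly correlated $m$ (Proposition~\ref{key}). We then delete a small part of each $E_n$ and apply the second moment method.

The decomposition into Bohr sets comes from \cite{BHV,Chow,CT1}. The deletion is in the spirit of the restrictions on numerators in \cite{Sch,CT2}. Lemma~\ref{orders} exploits the polynomial growth of sumsets of Bohr sets, which is familiar in additive combinatorics \cite{TV}.
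\end{remark}

\subsection{Corollaries}

In this subsection $d\ge1$.

\subsubsection{Fibres on which Gallagher's series decides}

If $\Pi$ has infinitely many zeros, then $W(\psi)=[0,1]$. Otherwise put
\[
R_N(\alpha,\gamma):=\sum_{n\le N,\ \Pi(n)\ne0}\frac1{\Pi(n)}.
\]

\begin{corollary}\label{C1}
Fix $\alpha,\gamma,\delta$ such that $\Pi$ has finitely many zeros.
\begin{itemize}
\item[\rm(i)] Divergence of \eqref{series} implies $|W(\psi)|=1$ for every $\psi$ if and only if $R_N(\alpha,\gamma)\gg N(\log N)^d$ for large $N$.
\item[\rm(ii)] Convergence of \eqref{series} implies $|W(\psi)|=0$ for every $\psi$ if and only if $R_N(\alpha,\gamma)\ll N(\log N)^d$ for large $N$.
\end{itemize}
\end{corollary}

\begin{proof}
By Theorem~\ref{T1}, the measure is decided by $\sum_{\Pi(n)\ne0}\psi(n)/\Pi(n)$. Partial summation gives both `if' statements. Conversely, suppose that non-negative sequences $u_n,v_n$ have partial sums with $V_{N_j}\ge2^j\max\{1,U_{N_j}\}$ along some sequence $N_j\to\infty$. Then $\psi=\sum_jV_{N_j}^{-1}1_{[1,N_j]}$ satisfies $\sum\psi(n)u_n<\infty$ and $\sum\psi(n)v_n=\infty$. Apply this to $1/\Pi(n)$ and $(\log n)^d$, in either order.
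\end{proof}

Call $\alpha$ \emph{Diophantine} if there are $c,w>0$ with $\|h\cdot\alpha\|\ge c|h|^{-w}$ for all non-zero $h\in\Z^d$, where $|h|=\sum|h_i|$.

\begin{corollary}\label{C2}
If \eqref{series} diverges and either $\gamma=0$ or $\alpha$ is Diophantine, then $|W(\psi)|=1$ for every $\delta$. If $\alpha$ is not Diophantine, there are $\gamma$ and $\psi$ such that \eqref{series} diverges and $|W(\psi)|=0$ for every $\delta$.
\end{corollary}

\begin{proof}
We may assume that $\Pi$ has finitely many zeros. For $\rho>0$ we have $\sum_{j\ge1,\,\rho\le2^{-j}}2^j\le2/\rho$. Therefore
\[
R_N(\alpha,\gamma)\gg\sum_{j\in\N^d}2^{|j|}\,\#\{n\le N:0<\rho_i(n)\le2^{-j_i}\text{ for all }i\}.
\]
For some $c'>0$ the cardinality is $\gg2^{-|j|}N$ whenever $N$ is large and $|j|\le c'\log N$. When $\gamma=0$ this is the pigeonhole principle. When $\alpha$ is Diophantine, the Erd\H os--Tur\'an--Koksma inequality \cite{KN} bounds the discrepancy of $(n\alpha)_{n\le N}$ by $O(H^{-1}+H^{d+w}/N)$ for any $H\ge1$, which suffices. Hence $R_N\gg N(\log N)^d$, and Corollary~\ref{C1} applies. (For $\gamma=0$ this bound is due to L\^e and Vaaler \cite{LV}.)

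Suppose now that $\alpha$ is not Diophantine. For every $j\in\N$ there is $h\neq0$ such that $N=(2|h|)^j$ satisfies $N\|h\cdot\alpha\|\le1/8$. Let $\Gamma_j$ be the set of $\gamma\in[0,1]^d$ with $\|h\cdot\gamma\|\ge1/4$ and with $\rho_i(n)\ge N^{-2}$ for all $i$ and all $n\le N$. Then $|\Gamma_j|\ge1/2-2d/N$. On $\Gamma_j$ we have $\max_i\rho_i(n)\ge1/(8|h|)$ for $n\le N$, so
\[
\int_{\Gamma_j}R_N(\alpha,\gamma)\,d\gamma\ll N(\log N)^{d-1}\log(8|h|)\ll N(\log N)^d/j.
\]
For large $j$ it follows that $R_N\ll N(\log N)^d/j$ on a set of measure at least $1/4$. The limsup of these sets has positive measure, so it contains a $\gamma$ for which $\Pi$ has no zeros. The proof of Corollary~\ref{C1} supplies $\psi$.
\end{proof}

\begin{remark}
Corollary~\ref{C2} removes the condition on the $q_j$ from the theorem of Beresnevich, Haynes and Velani. It also replaces the hypothesis of Chow and Technau by a necessary and sufficient one. The gain is strict for $d\ge2$. Indeed, if $\alpha_1$ has a large finite exponent of approximation and the other coordinates are generic, then $\alpha$ is Diophantine and $\omega^\times(\alpha)$ is large.
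\end{remark}

\subsubsection{Hausdorff measure and sums of reciprocals}

\begin{corollary}
Let $0<s<1$ and $\Psi=\min\{1/2,\psi/\Pi\}$. For all $\alpha,\gamma,\delta$, the Hausdorff measure $\mathcal H^s(W(\psi))$ is $0$ or $\infty$ according as $\sum n^{1-s}\Psi(n)^s$ converges or diverges.
\end{corollary}

\begin{proof}
In the convergent case, cover $W(\psi)$ by the closed intervals with centres $(t+\delta)/n$, $t\in\Z$, and radii $\Psi(n)/n$. In the divergent case, apply Theorem~\ref{T2} to the admissible function $n^{1-s}\Psi(n)^s$. It shows that the concentric intervals of radii $(\Psi(n)/n)^s$ have a limsup set of full measure. By the Mass Transference Principle \cite{BV}, the limsup set of the open intervals of radii $\Psi(n)/n$ then has infinite $\mathcal H^s$-measure in $[0,1]$.
\end{proof}

The last corollary sharpens \cite[Theorem 1.4]{BHV} and extends it to all $d$. See Borda \cite{Bor} for earlier asymptotic formulae for sums of this kind.

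\begin{corollary}
For every $\gamma\in\R^d$, every $\ve>0$ and almost every $\alpha\in\R^d$,
\[
\sum_{n\le N}\frac1{n\Pi(n)}=\frac{2^d}{(d+1)!}(\log N)^{d+1}+O\big((\log N)^{d+\ve}\big).
\]
\end{corollary}

\begin{proof}
Take $\psi(n)=1/(2n)$. The set of $(\alpha,\beta)\in[0,1]^{d+1}$ satisfying \eqref{ineq} has measure $y\sum_{j=0}^d(-\log y)^j/j!$, where $y=\min\{1,2^d/n\}$. Count solutions by Theorem~\ref{T2} with all $d+1$ coordinates free, and again by Theorem~\ref{T1}. Comparing the counts gives the stated formula for $\sum_{n\le N}\min\{1,1/(n\Pi(n))\}$, for almost every $\alpha$.

It remains to bound the terms with $n\Pi(n)<1$. By the Borel--Cantelli Lemma, almost every $\alpha$ has $n\Pi(n)>(\log n)^{-d-1}$ for large $n$. The integral of $1/(n\Pi(n))$ over the $\alpha\in[0,1]^d$ with $(\log n)^{-d-1}<n\Pi(n)<1$ is $\ll n^{-1}(\log n)^{d-1}\log\log n$. This is summable after division by $(\log n)^{d+\ve}$. So these terms contribute $O((\log N)^{d+\ve})$ almost surely.
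\end{proof}

\part{\Large Techniques and proofs}

In \S\S\ref{cells}--\ref{overlaps}, the function $\Psi:\N\to[0,1/2]$ is $C$-admissible and finitely supported, and $M\ge2$ satisfies
\[
\sum_n\Psi(n)\le M.
\]
Unless indicated otherwise, implied constants and the meaning of `large' depend only on $d$, $C$ and $\ve$.

\section{Bohr cells}\label{cells}

\subsection{Basic properties}

Let $L\in\{1,2,4,\dots\}$, and let each of $r_1,\dots,r_d$ be $0$ or an integer power of $2$. A \emph{cell} is a non-empty set
\[
B=\{n\in\N:L\le n<2L,\ \rho_i(n)\in[r_i,2r_i)\text{ for all }i\},
\]
where $[0,0)$ is read as $\{0\}$. The cells partition $\N$. We write $B(n)$ for the cell containing $n$, and $B[g]:=B\cap g\Z$. For $Y\in\N$ put
\[
T_B(Y):=\{h\in\Z:0\le h\le L/Y,\ \|h\alpha_i\|\le r_i/Y\text{ for all }i\}.
\]
Let $G_B(Y)\ge0$ be the generator of the subgroup of $\Z$ generated by $T_B(Y)$. Thus $G_B(Y)\mid G_B(Y')$ when $Y\le Y'$. Finally, let
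\[
B^*:=\{n-h:n\in B,\ h\in T_B(2)\}.
\]

\begin{lemma}\label{basic}
Let $B$ be a cell and $R,Y\in\N$.
\begin{itemize}
\item[\rm(i)] Suppose that $S\subset\Z$ lies in an interval of length $RL$ and that each $\alpha_iS$ lies, modulo $1$, in an interval of length $Rr_i$. Then $S$ splits into at most $(RY)^{d+1}$ classes, with $|x-x'|\in T_B(Y)$ for $x,x'$ in the same class.
\item[\rm(ii)] If $n\in B$ and $h\in T_B(2)$, then $\Psi(n)\le C\Psi(n-h)$. Each integer lies in $B^*$ for $O(1)$ cells $B$.
\item[\rm(iii)] If $n\in B$, then $\Psi(n)\,\#B^*\ll M$.
\item[\rm(iv)] Let $G=G_B(Y)$, and let $t,z\in\N$ satisfy $t\le Y/2$ and $t\le z/\gcd(z,G)$. Then $T_B(2)$ contains $t$ multiples of $G$ that are distinct modulo $z$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), cut each of the $d+1$ intervals into $RY$ equal parts.

For (ii), we have $n/2\le n-h\le n$ and $\rho_i(n-h)\le\rho_i(n)+r_i/2\le2\rho_i(n)$, so admissibility applies. Also, every $x\in B^*$ satisfies $L/2\le x<2L$ and $r_i/2\le\rho_i(x)\le5r_i/2$. Given $x$, this leaves $O(1)$ choices for $B$.

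By these inequalities, (i) applies to $B^*$ with $R=5$ and $Y=2$. Each class has at most $\#T_B(2)$ elements, and $\Psi(n)\,\#T_B(2)\le CM$ by (ii). This proves (iii).

For (iv), the image of $T_B(Y)$ in $\Z/z\Z$ contains $0$ and generates a subgroup of order $z/\gcd(z,G)$. Its $j$-fold sumsets increase strictly with $j$ until they fill this subgroup. So sums of $t$ elements of $T_B(Y)$ occupy at least $t$ residue classes, and these sums lie in $T_B(2)$.
\end{proof}

\subsection{Divisibility within a cell}

Put
\[
u_Y(n):=\gcd\big(n,G_{B(n)}(Y)\big),\qquad
\tau(n;H,Y):=\#\{e\le H:e\mid n/u_Y(n)\}.
\]
The factor $u_Y(n)$ may be extremely composite. Its cofactor, however, has few small divisors on average.

\begin{lemma}\label{moments}
Let $H,Y,k\in\N$ with $Y\ge2H^k$. Then
\[
\sum_n\Psi(n)\,\tau(n;H,Y)^k\ll_k H^\ve M.
\]
\end{lemma}

\begin{proof}
We claim that for $1\le q\le Y/2$,
\begin{equation}\label{sieve}
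\sum_{n:\ q\mid n/u_Y(n)}\Psi(n)\ll M/q.
\end{equation}
We may assume that $q\ge2$. Fix a cell $B$, and let $G=G_B(Y)$ and $S=\{n\in B:q\mid n/u_Y(n)\}$. If $G=0$, then $S$ is empty. Otherwise Lemma~\ref{basic}(iv) gives multiples $h_1,\dots,h_q\in T_B(2)$ of $G$ that are distinct modulo $qG$.

The map $(n,j)\mapsto n-h_j$ is injective on $S\times\{1,\dots,q\}$. To see this, suppose that $n-n'=h_j-h_{j'}=cG$. Then $u_Y(n)=u_Y(n')=u$, say, and $qu\mid cG$. Since $q\mid n/u$ and $n/u$ is coprime to $G/u$, we get $q\mid c$. Hence $j=j'$ and $n=n'$.

Lemma~\ref{basic}(ii) now gives $q\sum_{n\in S}\Psi(n)\le C\sum_{x\in B^*}\Psi(x)$. Summing over $B$ proves \eqref{sieve}.

Expand $\tau^k$ as a count of $k$-tuples of divisors, and group the tuples by their least common multiple $q\le H^k$. By the divisor bound, each $q$ arises from $O_k(H^{\ve/2})$ tuples. Summing \eqref{sieve} over $q$ completes the proof.
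\end{proof}

The next lemma controls the other factor. Note that $u/\gcd(m,u)$ is the order of $m$ in the additive group $\Z/u\Z$.

\begin{lemma}\label{orders}
Let $B$ be a cell, let $Y\in\N$ be large, and let $u\in\N$ divide $G_B(Y)$. As $m$ runs over the elements of $B$ with $u/\gcd(m,u)\le Y$, the quantity $\gcd(m,u)$ takes $O(Y^\ve)$ values.
\end{lemma}

\begin{proof}
By the divisor bound, it suffices to show that the orders of these $m$ have least common multiple at most $Y^{3d+6}$. Suppose not. Select $m_1,\dots,m_k$ among them, each at least doubling the least common multiple of the orders selected so far, and stop once it exceeds $Y^{3d+6}$. Then $k\le(3d+6)\log_2Y+1\le Y$, and the $m_j$ generate a subgroup of $\Z/u\Z$ with more than $Y^{3d+6}$ elements.

Each element of this subgroup is represented by $\sum c_jm_j$ with $0\le c_j<Y$. This is a sum of $s$ elements of $B$ for some $0\le s<Y^2$. For fixed $s$, such sums $x$ satisfy $sL\le x\le2sL$ and $\|x\alpha_i-s\gamma_i\|\le2sr_i$. Since $u$ divides every element of $T_B(Y)$, Lemma~\ref{basic}(i) with $R=4Y^2$ shows that they occupy at most $(4Y^3)^{d+1}$ classes modulo $u$. So the subgroup has at most $4^{d+1}Y^{3d+5}$ elements, a contradiction.
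\end{proof}

\section{Counting greatest common divisors}\label{gcds}

A \emph{pair} consists of integers $n>m\ge1$ with $\Psi(n)\Psi(m)>0$. For a pair we always write
\[
g=\gcd(n,m),\qquad a=n/g,\qquad b=m/g.
\]
Its \emph{level} is
\begin{equation}\label{level}
\min\left\{a,\ \max\Big\{\frac a{\#B(n)[g]},\ \frac a{\#B(m)[g]},\ \frac1{a\Psi(n)},\ \frac1{a\Psi(m)}\Big\}\right\}.
\end{equation}
Since the elements of $B(x)$ are less than $2x$, we have
\begin{equation}\label{triv}
\#B(n)[g]\le2a,\qquad\#B(m)[g]\le2b.
\end{equation}
This section is devoted to the following estimate.

\begin{proposition}\label{key}
Let $\lambda\ge M$ be a large integer. There is a set $\cP_\lambda$ of pairs of level at most $\lambda$ with the following properties.
\begin{itemize}
\item[\rm(i)] The sum of $\min\{\Psi(n),\Psi(m)\}$ over the pairs of level at most $\lambda$ that are not in $\cP_\lambda$ is $O(M/\lambda)$.
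\item[\rm(ii)] Let $\nu_\lambda(x)$ be the number of values of $(\gcd(x,y),B(y))$ as $y$ runs over the integers with $\{x,y\}\in\cP_\lambda$. Then
\[
\sum_x\Psi(x)\nu_\lambda(x)\ll\lambda^\ve M.
\]
\end{itemize}
\end{proposition}

Fix $\lambda$ and put
\[
Y:=\lambda^7,\qquad\Lambda:=\lambda^{7d+12}.
\]
A pair of level at most $\lambda$ is \emph{short} if $a\le\Lambda$ and \emph{long} otherwise. Its two members are called short or long \emph{partners} of each other. The short partners of $x$ have the form $xs/t$ with integers $1\le s,t\le\Lambda$. In particular there are at most $\Lambda^2$ of them.

\subsection{Rich divisors}

Call a divisor $g$ of $x$ \emph{rich} if $A=x/g$ satisfies
\[
\#B(x)[g]\ge A/\lambda,\qquad A\Psi(x)\ge\lambda^{-3},\qquad A\ge\lambda^{7d+10}.
\]
For a long pair, the maximum in \eqref{level} is at most $\lambda$, so \eqref{triv} gives $b\ge a/(2\lambda)\ge a/\lambda^2$. Hence
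\begin{equation}\label{long}
\text{in a long pair, $n\le\lambda^2m$ and $g$ is a rich divisor of both $n$ and $m$.}
\end{equation}

\begin{lemma}\label{rich}
Let $g$ be a rich divisor of $x\in B$, and let $G=G_B(Y)$. Then $G>0$ and
\[
g/\gcd(g,G)\le\lambda^6,\qquad G/\gcd(g,G)\le\lambda^{7d+2}.
\]
\end{lemma}

\begin{proof}
Suppose that the first inequality fails. By Lemma~\ref{basic}(iv), there are $\lambda^6$ elements $h\in T_B(2)$ that are distinct modulo $g$. The translates $B[g]-h$ are disjoint subsets of $B^*$. By Lemma~\ref{basic}(iii),
\[
\lambda^5A\le\#B^*\ll M/\Psi(x)\le\lambda^4A,
\]
which is impossible for large $\lambda$.

Next let $J=\lambda^{7d+2}$, and note that $JYg\le Ag/2<L\le Ag$. Cut $[L,2L)$ into at most $2A/J$ intervals of length at most $Jg$. Cut each $[\gamma_i-2r_i,\gamma_i+2r_i]$ into $4Y$ equal parts. Sorting $n\in B[g]$ by the positions of $n$ and of the $n\alpha_i$ modulo $1$ gives at most
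\[
2(4Y)^dA/J=2\cdot4^dA/\lambda^2<\#B[g]
\]
classes. Two elements of one class differ by some $qg\in T_B(Y)$ with $1\le q\le J$. So $G\mid qg$, and the remaining claims follow.
\end{proof}

The next statement is a form of Vinogradov's classical lemma on rotations that often visit a short interval.

\begin{lemma}\label{vino}
Let $g$ be a rich divisor of $x$, and suppose that $\rho:=\rho_i(x)\le\lambda^{-2}$. Then there is an integer $1\le q\le2\lambda$ with $\|qg\alpha_i\|\ll\lambda^2\rho g/x$.
\end{lemma}

\begin{proof}
Put $\theta=g\alpha_i$. The set $S=\{t\in\Z:gt\in B(x)\}$ has at least $A/\lambda$ elements and lies in an interval of length $A$. Also $\|t\theta-\gamma_i\|\le2\rho$ for $t\in S$. Two elements of $S$ differ by some $1\le q\le2\lambda$, and so $\eta:=\|q\theta\|\le4\rho$. We may assume that $\eta>0$.

Cover $S$ by $O(q+\eta A)$ progressions of difference $q$, each with at most $1+1/(2\eta)$ terms. Along one progression, $t\theta$ moves in equal steps of length $\eta$ through an arc of length at most $1/2$. The progression therefore contains at most $1+4\rho/\eta\le8\rho/\eta$ elements of $S$. Thus
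\[
A/\lambda\ll\lambda\rho/\eta+\rho A.
\]
As $\rho A\le A/\lambda^2$ and $\lambda$ is large, we obtain $\eta\ll\lambda^2\rho/A$.
\end{proof}

\subsection{Partners occupy few cells}

\begin{lemma}\label{few}
The partners of any $x\in\N$ lie in $O((\log\lambda)^{d+1})$ cells.
\end{lemma}

\begin{proof}
All partners lie in $[x/\Lambda,x\Lambda]$, so $L$ takes $O(\log\lambda)$ values. It remains to prove the same for each $r_i$. Fix $i$ and drop it from the notation. If $h,v\in\N$ and $h\mid v(y-y')$, then
\begin{equation}\label{dich}
\rho(y)>\frac1{2v}\qquad\text{or}\qquad\rho(y)\le\rho(y')+\frac{|y-y'|}h\,\|h\alpha\|.
\end{equation}
Indeed, if $\rho(y)\le1/(2v)$, then
$v\rho(y)=\|v(y\alpha-\gamma)\|\le v\rho(y')+\|v(y-y')\alpha\|$.

\noindent\textbf{Short partners.} We may assume that there are at least two. Order them by the size of $\rho$, and let $y_1,y_2$ be the first two. Put $h=|y_1-y_2|$, so that $\|h\alpha\|\le2\rho(y_2)$. For any short partner $y$, write $y=xs/t$ and $y_j=xs_j/t_j$ as above. Then
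\[
\frac{y-y_2}h=\pm\frac{t_1(st_2-s_2t)}{t(s_1t_2-s_2t_1)},
\]
with numerator and denominator at most $\Lambda^3$ in absolute value. By \eqref{dich}, every short partner $y\ne y_1$ satisfies
\[
\rho(y)>1/(2\Lambda^3)\qquad\text{or}\qquad\rho(y_2)\le\rho(y)\le3\Lambda^3\rho(y_2).
\]
This allows $O(\log\lambda)$ values of $r$.

\noindent\textbf{Long partners.} Let $y_1$ be a long partner with $\rho(y_1)$ least. If $\rho(y_1)>\lambda^{-2}$, we are done. Otherwise apply Lemma~\ref{vino} to the rich divisor $g_1=\gcd(x,y_1)$ of $y_1$. It gives $h=qg_1$ with $q\le2\lambda$ and $\|h\alpha\|/h\ll\lambda^2\rho(y_1)/y_1$.

Let $y$ be any long partner and $g=\gcd(x,y)$. Both $g$ and $g_1$ are rich divisors of $x$. By Lemma~\ref{rich}, the fraction $g/g_1$ has denominator $D\le\lambda^{7d+8}$. Hence $h\mid v(y-y_1)$ with $v=qD\le\Lambda$. Also $|y-y_1|\le\lambda^4y_1$ by \eqref{long}. Now \eqref{dich} gives
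\[
\rho(y)>1/(2\Lambda)\qquad\text{or}\qquad\rho(y_1)\le\rho(y)\ll\lambda^6\rho(y_1).
\]
Again $r$ takes $O(\log\lambda)$ values.
\end{proof}

\subsection{Proof of Proposition~\ref{key}}

We shall repeatedly use the elementary fact that
\begin{equation}\label{fact}
u'\mid u\quad\Longrightarrow\quad\frac{\gcd(y,u)}{\gcd(y,u')}\ \text{ divides }\ \frac u{u'}.
\end{equation}
Fix an integer $k$ with $k\ve\ge14d+26$. Put $Y_1=2\Lambda^{2k}$ and
\[
X:=\{y\in\N:\tau(y;\Lambda^2,Y_1)>\lambda^\ve\}.
\]
Lemma~\ref{moments} gives $\sum_y\Psi(y)\tau(y;\Lambda^2,Y_1)^k\ll\lambda M$. Therefore
\[
\sum_{y\in X}\Psi(y)\ll\lambda^{1-k\ve}M\le M/(\lambda\Lambda^2).
\]
Let $\cP_\lambda$ consist of all long pairs and all short pairs with no member in $X$. Each element of $X$ has at most $\Lambda^2$ short partners, so (i) holds.

For (ii), fix $x$ and a cell $B'$. We count the values of $\gcd(x,y)$ over $y\in B'$ with $\{x,y\}\in\cP_\lambda$.

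\noindent\textbf{Short partners.} Fix one such short partner $y_1$, if any exists. Then $y_1\notin X$. Let $u=u_{Y_1}(y_1)$, which divides both $y_1$ and $G_{B'}(Y_1)$. For a short partner $y\in B'$ of $x$, put
\[
o=y_1/\gcd(y,y_1),\qquad o'=u/\gcd(y,u).
\]
Since $o$ is the denominator of $y/y_1$, we have $o\le\Lambda^2$. By \eqref{fact}, $o/o'$ is an integer dividing $y_1/u$. It therefore takes at most $\tau(y_1;\Lambda^2,Y_1)\le\lambda^\ve$ values. Next, $o'\le Y_1=\lambda^{O(1)}$, so Lemma~\ref{orders} leaves $O(\lambda^\ve)$ values for $o'$.

The number $o$ determines $\gcd(y,y_1)$, and hence $\gcd(x,y,y_1)$. Finally, by \eqref{fact}, the quotient $\gcd(x,y)/\gcd(x,y,y_1)$ divides the fixed integer $x/\gcd(x,y_1)\le\Lambda$. So $\gcd(x,y)$ takes $O(\lambda^{3\ve})$ values.

\noindent\textbf{Long partners.} Put
\[
G=G_{B(x)}(Y),\quad G'=G_{B'}(Y),\quad u=\gcd(x,G),\quad u'=\gcd(u,G').
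\]
For a long partner $y\in B'$, factor $g=\gcd(x,y)$ as
\[
g=w\,w'\gcd(y,u'),\qquad w=\frac g{\gcd(y,u)},\quad w'=\frac{\gcd(y,u)}{\gcd(y,u')}.
\]
Note that $\gcd(y,u)=\gcd(g,G)$ and $\gcd(y,u')=\gcd(g,G,G')$. By \eqref{fact}, $w'$ divides $g/\gcd(g,G')$. Lemma~\ref{rich}, applied to both $x$ and $y$, now gives $w,w'\le\lambda^6$ and
\begin{equation}\label{uu}
\frac u{u'}\cdot\frac{u'}{\gcd(y,u')}=\frac{w'u}{\gcd(g,G)}\le\lambda^{7d+8}\le\Lambda.
\end{equation}
We count the three factors of $g$ in turn. By \eqref{fact}, $w\mid x/u$, so $w$ takes at most $\tau(x;\lambda^6,Y)$ values. Likewise $w'$ divides the fixed integer $u/u'\le\Lambda$, so it takes $O(\lambda^\ve)$ values. Lastly $u'\mid G_{B'}(\Lambda)$, so \eqref{uu} and Lemma~\ref{orders} leave $O(\lambda^\ve)$ values for $\gcd(y,u')$.

Combining the two counts with Lemma~\ref{few}, we obtain
\[
\nu_\lambda(x)\ll\lambda^{4\ve}\tau(x;\lambda^6,Y).
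\]
Lemma~\ref{moments} with $k=1$ gives (ii), after renaming $\ve$.\qed

\section{Overlap estimates}\label{overlaps}

Fix $\delta\in\R$ and let $E_n=\{\beta\in\R/\Z:\|n\beta-\delta\|<\Psi(n)\}$, so that $|E_n|=2\Psi(n)$. For a pair $n>m$, put
\[
\kappa(n,m):=\min\{\Psi(n)/a,\ \Psi(m)/b\}.
\]

\subsection{Two preliminary bounds}

The first bound is standard; compare \cite[Chapter 3]{Har}.

\begin{lemma}\label{pairbound}
For every pair, $|E_n\cap E_m|\le|E_n|\,|E_m|+2\kappa(n,m)$.
\end{lemma}

\begin{proof}
The map $\beta\mapsto g\beta$ preserves measure. After this substitution the two sets consist of intervals with centres $(s+\delta)/a$ and $(s'+\delta)/b$, and radii $r=\Psi(n)/a$ and $r'=\Psi(m)/b$. Let $f(z)=|(-r,r)\cap(z-r',z+r')|$. The map $(s,s')\mapsto bs-as'$ is a bijection from $\Z^2/\Z(a,b)$ to $\Z$, so
\[
|E_n\cap E_m|=\sum_{t\in\Z}f\Big(\frac{t+(b-a)\delta}{ab}\Big).
\]
Each set $\{f>c\}$ is an interval. Hence the sum is at most $ab\int f+\max f=4abrr'+2\min\{r,r'\}$.
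\end{proof}

The second bound shows that when $\Psi$ is small, the overlaps with a given $g$ are confined to few components of $E_n$.

\begin{lemma}\label{slopes}
Let $n=ga$, $\Delta>0$ and $\Psi(n)\le\Delta/a$. Let $U$ be the union of the sets $E_{gb}$ with $1\le b<a$, $\gcd(a,b)=1$ and $\Psi(gb)\le\Delta/a$. Then
\[
|E_n\cap U|\le(a^{-1}+8\Delta)\,|E_n|.
\]
\end{lemma}

\begin{proof}
The set $E_n$ consists of $a$ parts of equal measure, according to the class modulo $a$ of the integer $s$ with $|n\beta-s-\delta|<\Psi(n)$. Suppose that also $|gb\beta-s'-\delta|<\Psi(gb)$, with $b$ as in the statement. Put $j=a-b$ and $t=bs-as'$. Eliminating $\beta$ gives
\[
|t-j\delta|<2\Delta,\qquad1\le j<a.
\]
Moreover $t\equiv-js\pmod a$ and $\gcd(j,a)=1$. So the rational number $t/j$ determines $s$ modulo $a$.

Choose one point $(j,t)$ for each value of $t/j$ that occurs, and order these points by slope. Consecutive points form triangles with the origin. These triangles have disjoint interiors and area at least $1/2$. They lie in the parallelogram $0\le x\le a$, $|y-x\delta|\le2\Delta$, of area $4a\Delta$. Thus at most $1+8a\Delta$ slopes occur, and $U$ meets at most that many parts of $E_n$.
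\end{proof}

\subsection{Removing the large overlaps}

\begin{proposition}\label{trim}
There are measurable sets $F_n\subset E_n$ such that
\[
\sum_n|E_n\setminus F_n|\ll M^{-1},\qquad
\sum_{n,m}\max\big\{0,\ |F_n\cap F_m|-|E_n|\,|E_m|\big\}\ll M^{1+\ve}.
\]
\end{proposition}

\begin{proof}
We may assume that $\ve\le1/10$. Let $\lambda_0$ be the least integer $\ge M^5$ that is large enough for Proposition~\ref{key}, and let $\lambda$ run over $\lambda_0,2\lambda_0,4\lambda_0,\dots$. Assign each pair to the least $\lambda$ that is at least its level. By Proposition~\ref{key}(i), the pairs that are not in their assigned $\cP_\lambda$ contribute $\ll\sum_\lambda M/\lambda\ll1$ to $\sum\kappa(n,m)$. From now on we consider the pairs that are assigned to $\lambda$ and lie in $\cP_\lambda$.

We group these pairs in two ways. An \emph{$n$-block} consists of the pairs with given $n$, $g$ and $B(m)$. It has at most $\min\{a,\#B(m)[g]\}$ members, and each $n$ has at most $\nu_\lambda(n)$ such blocks. An \emph{$m$-block} consists of the pairs with given $m$, $g$ and $B(n)$. Within it $a$ varies by a factor less than $2$, and there are at most $\#B(n)[g]\le2a$ members. Each $m$ has at most $\nu_\lambda(m)$ such blocks.

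As $\kappa\le\Psi(n)/a$, every $n$-block contributes at most $\Psi(n)$ to $\sum\kappa$. By Proposition~\ref{key}(ii), the total for $\lambda=\lambda_0$ is $\ll\lambda_0^\ve M\ll M^{1+5\ve}$.

Now let $\lambda>\lambda_0$, so that the level exceeds $\lambda/2$. Place each pair in the first of the following cases that applies.

\noindent\textbf{Case (1):} $\#B(m)[g]\le\lambda^{-1/4}a$. These pairs contribute at most $\lambda^{-1/4}\Psi(n)$ in each $n$-block. In all later cases $b\ge\lambda^{-1/4}a/2$ by \eqref{triv}, and so
\begin{equation}\label{kap}
\kappa(n,m)\le2\lambda^{1/4}\Psi(m)/a.
\end{equation}

\noindent\textbf{Case (2):} $\Psi(m)\le\lambda^{-1/2}\Psi(n)$. By \eqref{kap}, the contribution in each $n$-block is $\ll\lambda^{-1/4}\Psi(n)$.

\noindent\textbf{Case (3):} $\Psi(n)\le\lambda^{-1/2}\Psi(m)$. Since $\kappa\le\Psi(n)/a$, the contribution in each $m$-block is $\ll\lambda^{-1/2}\Psi(m)$.

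\noindent\textbf{Case (4):} $\#B(n)[g]\le\lambda^{-1/2}a$. By \eqref{kap}, the contribution in each $m$-block is $\ll\lambda^{-1/4}\Psi(m)$.

By Proposition~\ref{key}(ii), Cases (1)--(4) contribute $\ll\sum_\lambda\lambda^{\ve-1/4}M\ll M$ in all.

\noindent\textbf{Case (5):} none of the above. The first two entries of the maximum in \eqref{level} are then less than $\lambda^{1/2}\le\lambda/2$. Since the level exceeds $\lambda/2$, we have
\[
a>\lambda/2,\qquad\min\{\Psi(n),\Psi(m)\}<2/(\lambda a).
\]
As Cases (2) and (3) fail, both $\Psi(n)$ and $\Psi(m)$ are at most $2\lambda^{-1/2}/a$.

Define $F_n$ by deleting from $E_n$ every $E_m$ such that $n>m$ is a pair in Case (5), for any $\lambda$. Apply Lemma~\ref{slopes} with $\Delta=2\lambda^{-1/2}$. For given $n$, $\lambda$ and $g$, it bounds the deleted measure by $O(\lambda^{-1/2}\Psi(n))$. Hence
\[
\sum_n|E_n\setminus F_n|\ll\sum_{\lambda>\lambda_0}\lambda^{-1/2}\sum_n\Psi(n)\nu_\lambda(n)\ll\lambda_0^{-2/5}M\le M^{-1}.
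\]
Pairs in Case (5) have $F_n\cap F_m=\emptyset$. For all other pairs we use Lemma~\ref{pairbound}, having shown that their sum of $\kappa$ is $\ll M^{1+5\ve}$. The terms $n=m$ contribute at most $2M$. Renaming $\ve$ completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{T2}}

\subsection{The maximal inequality on a line}

Let $\ell=1$. The left side of \eqref{max} is at most $2\Phi(N)$, so we may assume that $M:=\Phi(N)\ge2$. Replace $\Psi$ by $\min\{\Psi,1/2\}1_{[1,N]}$. This preserves $C$-admissibility and changes the sets $E_n$ with $n\le N$ by null sets only.

Take $F_n$ from Proposition~\ref{trim}. For an interval $I$ of integers, put $D_I=\sum_{n\in I}(1_{F_n}-|E_n|)$. Expanding the square gives
\[
\int D_I^2=\sum_{n,m\in I}\big(|F_n\cap F_m|-|E_n|\,|E_m|\big)+2\sum_{n\in I}|E_n|\sum_{m\in I}|E_m\setminus F_m|.
\]
So for any family of disjoint intervals $I$,
\begin{equation}\label{var}
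\sum_I\int D_I^2\ll M^{1+\ve}.
\end{equation}

We now use the dyadic argument of Rademacher and Menshov; compare \cite[Chapter 1]{Har}. Choose integers $0=N_0\le N_1\le\dots\le N_{2^J}=N$ with $2^J\ll M$ and $\Phi(N_{i+1})-\Phi(N_i)\le2$. For each $0\le j\le J$, the intervals $(N_{i2^j},N_{(i+1)2^j}]$ form a disjoint family. Every $(0,N_i]$ is a disjoint union of at most $J+1$ intervals from these families. By the Cauchy--Schwarz inequality and \eqref{var},
\[
\int\max_iD_{(0,N_i]}^2\ll(J+1)^2M^{1+\ve}\ll M^{1+2\ve}.
\]
Since $Q(\beta,\cdot)$ and $\Phi$ are non-decreasing,
\[
\max_{N'\le N}|Q(\beta,N')-\Phi(N')|\le2+\max_i|D_{(0,N_i]}(\beta)|+\sum_n1_{E_n\setminus F_n}(\beta).
\]
Integrating proves \eqref{max} for $\ell=1$, with a constant independent of $\alpha,\gamma,\delta$.

\subsection{Fibres of higher dimension}

This uniformity allows us to treat the free coordinates one at a time. Write $x_j(n)=\|n\beta_j-\delta_j\|$, and let $t_1,\dots,t_\ell$ be independent and uniform on $(0,1/2)$. For $0\le j\le\ell$ put
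\[
Q_j(N')=\#\{n\le N':x_1(n)\cdots x_j(n)\,t_{j+1}\cdots t_\ell<\Psi(n)\},
\]
and let $\overline Q_j(N')$ be its mean over $t_{j+1},\dots,t_\ell$. For fixed $n$, the $x_j(n)$ have the same joint distribution as the $t_j$. Hence $\overline Q_\ell=Q$ and $\overline Q_0=\Phi$, and each $Q_j(N)$ has overall mean $\Phi(N)$.

Fix $j\ge1$. Fix also $t_{j+1},\dots,t_\ell$ and $\beta_1,\dots,\beta_{j-1}$, outside the null set on which some $x_i(n)$ vanishes. The function
\[
\Psi'(n)=\frac{\Psi(n)}{x_1(n)\cdots x_{j-1}(n)\,t_{j+1}\cdots t_\ell}
\]
is $2^{j-1}C$-admissible with respect to $(\alpha,\beta_1,\dots,\beta_{j-1})$ and $(\gamma,\delta_1,\dots,\delta_{j-1})$. Its main term $\Phi'(N')=\sum_{n\le N'}\min\{1,2\Psi'(n)\}$ is the mean of $Q_{j-1}(N')$ over $t_j$. The case $\ell=1$ gives
\[
\int_0^1\max_{N'\le N}|Q_j(N')-\Phi'(N')|\,d\beta_j\ll\Phi'(N)^{1/2+\ve}.
\]
Average over the variables that were fixed. As $z\mapsto z^{1/2+\ve}$ is concave, we obtain
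\[
\int_{[0,1]^\ell}\max_{N'\le N}|\overline Q_j(N')-\overline Q_{j-1}(N')|\,d\beta\ll\Phi(N)^{1/2+\ve}.
\]
Summing over $j$ proves \eqref{max}.

\subsection{The almost sure formula}

Suppose that $\Phi$ is unbounded, and let $K_j$ be the largest integer with $\Phi(K_j)\le2^j$. Apply \eqref{max} with $\ve/2$ in place of $\ve$. By Markov's inequality,
\[
\max_{N\le K_j}|Q(\beta,N)-\Phi(N)|\le2^{j(1/2+\ve)}
\]
outside a set of measure $O(2^{-j\ve/2})$. By the Borel--Cantelli Lemma, almost every $\beta$ satisfies this for all large $j$. For $K_{j-1}<N\le K_j$ we have $\Phi(N)>2^{j-1}$, and \eqref{asym} follows. This proves Theorem~\ref{T2}, and with it Theorem~\ref{T1}.\qed

\begin{thebibliography}{99}
\footnotesize

\bibitem{BHV} V. Beresnevich, A. Haynes and S. Velani, \emph{Sums of reciprocals of fractional parts and multiplicative Diophantine approximation}, Mem. Amer. Math. Soc. 263 (2020); arXiv:1511.06862.

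\bibitem{BV} V. Beresnevich and S. Velani, \emph{A mass transference principle and the Duffin--Schaeffer conjecture for Hausdorff measures}, Ann. of Math. 164 (2006), 971--992.

\bibitem{Bor} B. Borda, \emph{Remarks on sums of reciprocals of fractional parts}, arXiv:2305.07394.

\bibitem{Chow} S. Chow, \emph{Bohr sets and multiplicative Diophantine approximation}, Duke Math. J. 167 (2018), 1623--1642.

\bibitem{CT1} S. Chow and N. Technau, \emph{Higher-rank Bohr sets and multiplicative Diophantine approximation}, Compos. Math. 155 (2019), 2214--2233.

\bibitem{CT2} S. Chow and N. Technau, \emph{Littlewood and Duffin--Schaeffer-type problems in Diophantine approximation}, Mem. Amer. Math. Soc. 296 (2024); arXiv:2010.09069.

\bibitem{CT3} S. Chow and N. Technau, \emph{Counting multiplicative approximations}, arXiv:2203.10380.

\bibitem{DS} R. J. Duffin and A. C. Schaeffer, \emph{Khintchine's problem in metric Diophantine approximation}, Duke Math. J. 8 (1941), 243--255.

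\bibitem{Gal} P. X. Gallagher, \emph{Metric simultaneous Diophantine approximation}, J. London Math. Soc. 37 (1962), 387--390.

\bibitem{Har} G. Harman, \emph{Metric Number Theory}, Clarendon Press, 1998.

\bibitem{HR} M. Hauke-Treuer and F. A. Ram\'irez, \emph{On metric multiplicative Diophantine approximation}, arXiv:2611.24582.

\bibitem{KM} D. Koukoulopoulos and J. Maynard, \emph{On the Duffin--Schaeffer conjecture}, Ann. of Math. 192 (2020), 251--307.

\bibitem{KN} L. Kuipers and H. Niederreiter, \emph{Uniform Distribution of Sequences}, Wiley, 1974.

\bibitem{LV} T. H. L\^e and J. D. Vaaler, \emph{Sums of products of fractional parts}, Proc. London Math. Soc. 111 (2015), 561--590.

\bibitem{LTZ} Q. Li, B. Tan and Q.-L. Zhou, \emph{Inhomogeneous fiber refinement of Gallagher's theorem}, arXiv:2611.01781.

\bibitem{OAI} OpenAI, \emph{The weak inhomogeneous Duffin--Schaeffer conjecture}, preprint (2026), github.com/openai/math.

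\bibitem{Sch} W. M. Schmidt, \emph{Metrical theorems on fractional parts of sequences}, Trans. Amer. Math. Soc. 110 (1964), 493--518.

\bibitem{TZ} B. Tan and Q.-L. Zhou, \emph{Metric theory of inhomogeneous multiplicative Diophantine approximation}, arXiv:2612.20871.

\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

\bibitem{WY} Y. Wang and K. R. Yu, \emph{A note on some metrical theorems in Diophantine approximation}, Chinese Ann. Math. 2 (1981), 1--12.

\end{thebibliography}
\end{document}
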